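\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\BC}{\operatorname{BC}}
\newcommand{\IN}{\operatorname{IN}}
\newcommand{\del}{\backslash}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\mac}[1]{^{\langle #1\rangle}}

\title{Sharp log-concavity and a $g$-theorem for broken circuit complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(h_0,\dots,h_s)$ be the $h$-vector of the broken circuit complex or the independence complex of a matroid, and let $g_i=h_i-h_{i-1}$. We prove that
$h_i^2-h_{i-1}h_{i+1}\ge h_{i-1}\max(g_{i+1},0)/i$,
and we determine the cases of equality. This sharpens the log-concavity theorem of Ardila, Denham and Huh, and it implies the ultra-log-concavity of the $f$-vectors. We then prove that $(g_i)$ is an $O$-sequence for as long as $(h_i)$ is nondecreasing. This settles the remaining part of a question of Swartz from 2003, proves a statement proposed by H\`a, Stokes and Zanello, and gives Stanley's pure $O$-sequence conjecture for all matroids with nondecreasing $h$-vector. The proofs use only deletion--contraction, linear algebra and Macaulay's theorem.
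\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a loopless matroid. Throughout, $\Delta$ denotes its broken circuit complex $\BC(M)$, its reduced broken circuit complex, or its independence complex $\IN(M)$. Let $(h_0,\dots,h_s)$ be the $h$-vector of $\Delta$, with $h_s\ne0$. Put $h_i=0$ for all other $i$, and
\[
g_i=h_i-h_{i-1}.
\]
The complex $\BC(M)$ is a cone over the reduced complex, and every independence complex is a reduced broken circuit complex \cite[Theorem 4.2]{Bry77}. So broken circuit complexes are the general case. Their $h$-vectors are also those of the Orlik--Terao algebras of hyperplane arrangements \cite{PS}.

Recall that $(1,a_1,a_2,\dots)$ is an \emph{$O$-sequence} if it counts the monomials of an order ideal by degree. By Macaulay's theorem this means that the $a_i$ are nonnegative integers with $a_{i+1}\le a_i\mac{i}$ for $i\ge1$; see Section \ref{sec:mac}.

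\subsection{What was known}
The $h$-vector of an independence complex satisfies
\begin{enumerate}[(1)]
\item $h_0\le h_1\le\dots\le h_{\lfloor s/2\rfloor}$;
\item $h_i\le h_{s-i}$ for $i\le s/2$;
\item $(g_0,\dots,g_{\lfloor s/2\rfloor})$ is an $O$-sequence.
\end{enumerate}
Chari \cite{Ch} proved (1) and (2). Swartz \cite{Sw} proved all three by finding $g$-elements, that is, Lefschetz elements, in an Artinian reduction of the face ring. He also showed that broken circuit complexes need not have $g$-elements, and asked whether they nevertheless satisfy (1)--(3). Le \cite{Le}, who classified the symmetric $h$-vectors of broken circuit complexes and the Gorenstein Orlik--Terao algebras, singled out (2) as a major open question.

Juhnke-Kubitzke and Le \cite{JL} reduced (1) and (2) to unimodality. Log-concavity, $h_i^2\ge h_{i-1}h_{i+1}$, was proved by Huh \cite{Huh} for matroids representable in characteristic zero. Ardila, Denham and Huh \cite{ADH} proved it for all matroids, using the Hodge theory of conormal fans; another proof is in \cite{BEST}. This settled (1) and (2). As far as we know, (3) has remained open for broken circuit complexes.

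For independence complexes, Stanley \cite{St77} conjectured that the $h$-vector is a \emph{pure} $O$-sequence, meaning that the order ideal can be chosen with all maximal monomials of the same degree. As the first of two steps towards this conjecture, H\`a, Stokes and Zanello \cite{HSZ} proposed that (3) continues to hold for as long as the $h$-vector is nondecreasing; see also \cite[Section 3]{MNZ}.

For $f$-vectors, log-concavity \cite{AHK} has been sharpened to ultra-log-concavity, which is tight for uniform matroids. For $\IN(M)$ this was Mason's conjecture, proved in \cite{ALOV,BH}. For $\BC(M)$ it was Brylawski's conjecture \cite{Bry82}, recently proved by Dong, Liu and Mao \cite{DLM}. The direct analogue for $h$-vectors would say that $h_i/\binom{h_1+i-1}{i}$ is log-concave. This is false: the direct sum of a $3$-circuit and a $6$-circuit has broken circuit $h$-vector $(1,2,2,2,2,1)$.

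\subsection{Results}
Our first theorem is a form of log-concavity for $h$-vectors that is tight for uniform matroids. Write $a^+=\max(a,0)$.

\begin{mainthm}\label{thm:A}
For $1\le i\le s$,
\begin{equation}\label{eq:A}
h_i^2-h_{i-1}h_{i+1}\ \ge\ \frac1i\,h_{i-1}\,g_{i+1}^+ .
\end{equation}
Equality holds if and only if $h_{i-1}=h_i=h_{i+1}$, or every set of at most $i+1$ vertices of $\Delta$ is a face.
\end{mainthm}

In particular, $h_i^2>h_{i-1}h_{i+1}$ unless the three terms are equal. Replacing $g_{i+1}^+$ by $g_{i+1}$ in \eqref{eq:A} and rearranging gives
\begin{equation}\label{eq:eta}
\eta_1\ge\eta_2\ge\dots\ge\eta_{s+1},\qquad\text{where }\ \eta_i=\frac{i\,g_i}{h_{i-1}} .
\end{equation}

Our second theorem is the $g$-theorem, on the whole increasing range.

\begin{mainthm}\label{thm:B}
If $i\ge1$ and $g_{i+1}>0$, then $g_i>0$ and $g_{i+1}\le g_i\mac{i}$. Consequently $(g_0,\dots,g_m)$ is an $O$-sequence whenever $h_0\le\dots\le h_m$.
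\end{mainthm}

Together with (1), this proves (3) for all broken circuit complexes and all Orlik--Terao algebras, and so completes the answer to Swartz's question. For independence complexes it is the statement proposed in \cite{HSZ}. Neither theorem follows formally from the earlier inequalities. For example, $(1,4,7,10,14)$ is a log-concave $O$-sequence satisfying (1)--(3), and it violates both theorems.

\begin{corollary}\label{cor:f}
Let $f_k$ be the number of $k$-element faces of $\Delta$, and let the facets have $d$ elements. Then
\[
\frac{(k+1)f_{k+1}}{f_k}\le\frac{kf_k}{f_{k-1}}-1\qquad(1\le k\le d-1).
\]
In particular, $f_k/\binom nk$ is log-concave, where $n$ is the number of vertices.
\end{corollary}

Thus Theorem \ref{thm:A} implies the conjectures of Mason and Brylawski just mentioned.

\begin{corollary}\label{cor:St}
Stanley's conjecture holds for every matroid whose independence complex satisfies $h_{s-1}\le h_s$. In particular, it holds for every matroid of rank $r$ with $r+1$ pairwise disjoint bases.
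\end{corollary}

This includes the case of truncations, proved in \cite{CKV}. We do not prove Stanley's conjecture in general.

\subsection{The method}
We attach to each matroid explicit quadratic forms built from beta invariants. We show by deletion--contraction that they have at most one positive eigenvalue, \emph{even after one diagonal entry is increased} by a prescribed amount (Theorem \ref{thm:sig}). The increase produces the right side of \eqref{eq:A}. The same forms then supply an element at which Macaulay's bound passes from the deletion and the contraction to the matroid itself.

Several ingredients have geometric origins. The weights in Section \ref{sec:w} are, up to sign, those of the Chern--Schwartz--MacPherson cycles of L\'opez de Medrano, Rinc\'on and Shaw \cite{LRS}. Lemmas \ref{lem:dc} and \ref{lem:sum}(a) are versions of their deletion--contraction and balancing formulas. The vectors $\gamma,\delta$ are modelled on the classes with these names in \cite{ADH}, and the splitting of $\delta$ is suggested by \cite{DGS}. The decomposition in Lemma \ref{lem:split}(b) is modelled on \cite{BHMPW}. Inductive proofs that a form has one positive eigenvalue appear in \cite{ALOV,BH,BL,CP}. We use none of these results, and prove what we need directly.

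\section{Weights of chains}\label{sec:w}

For a matroid $M$ of rank $r$ on $E$, with Tutte polynomial $T_M$, put
\[
h(M)=\sum_i h_i(M)\,t^i=t^r\,T_M(1/t,0),\qquad g_i(M)=h_i(M)-h_{i-1}(M).
\]
For $E\ne\emptyset$, let $\beta(M)=h_{r-1}(M)$ be Crapo's beta invariant. Inequalities between polynomials are coefficientwise. We write $A+e$ and $A-e$ for adding and removing an element. A matroid is \emph{free} if all its elements are coloops. We use the following standard facts \cite{Bj,BO}.
\begin{itemize}
\item We have $h(M)\ge0$, and $h$ is multiplicative on direct sums. If $M$ has a loop then $h(M)=0$. If $M$ is free or empty then $h(M)=1$.
\item If $M$ is loopless and nonempty, then $h(M)$ is the $h$-polynomial of $\BC(M)$ and depends only on the lattice of flats. Its degree $s$ is at most $r-1$, and $h_0=1,h_1,\dots,h_s$ are positive. If $M$ is simple then $h_1=|E|-r$.
\item We have $\beta(M)>0$ if and only if $M$ is loopless and connected.
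\item If $e$ is neither a loop nor a coloop, then
\begin{equation}\label{eq:dc}
h(M)=h(M\del e)+t\,h(M/e).
\end{equation}
\end{itemize}

For nonempty sets $A\subseteq E$, and for $\emptyset\ne A\subsetneq B\subseteq E$, define
\begin{align*}
w_M(A)&=\beta(M|A)\,t^{r(A)}\,h(M/A),\\
w_M(A,B)&=\beta(M|A)\,\beta\big((M|B)/A\big)\,t^{r(B)}\,h(M/B).
\end{align*}
These polynomials are nonnegative, and
\begin{equation}\label{eq:fact}
w_M(A,B)=\beta(M|A)\,t^{r(A)}\,w_{M/A}(B\setminus A).
\end{equation}
All weights vanish if $M$ has a loop. A weight also vanishes if one of its arguments is not a flat, since the contraction by that set has a loop.

\begin{lemma}\label{lem:dc}
Let $e$ be neither a loop nor a coloop. For nonempty $A\subseteq E-e$, and for $A\subsetneq B\subseteq E-e$,
\begin{align*}
w_M(A)+w_M(A+e)&=w_{M\del e}(A)+t\,w_{M/e}(A),\\
w_M(A,B)+w_M(A,B+e)+w_M(A+e,B+e)&=w_{M\del e}(A,B)+t\,w_{M/e}(A,B).
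\end{align*}
\end{lemma}

\begin{proof}
For a matroid $N$ put $\chi(N)=(-t)^{-r(N)}h(N)$ and $b(N)=(-1)^{r(N)-1}\beta(N)$. Then $\chi(N)=\chi(N\del e)-\chi(N/e)$ whenever $e$ is not a coloop. Also $b(N)=b(N\del e)-b(N/e)$ whenever $N$ has at least two elements. These follow from \eqref{eq:dc}; in the permitted loop and coloop cases both sides are zero. We have
\[
w_M(A,B)=(-t)^r\,b(M|A)\,b\big((M|B)/A\big)\,\chi(M/B).
\]
Let $b_1',b_2',\chi'$ be the last three factors for the chain $(A,B)$ in $M\del e$, and let $b_1'',b_2'',\chi''$ be those in $M/e$. Since $e$ is not a coloop of $M/B$, the left side of the second identity is $(-t)^r$ times
\[
b_1'b_2'(\chi'-\chi'')+b_1'(b_2'-b_2'')\chi''+(b_1'-b_1'')b_2''\chi''=b_1'b_2'\chi'-b_1''b_2''\chi''.
\]
As $M\del e$ and $M/e$ have ranks $r$ and $r-1$, this is the right side. The first identity is the same computation with one factor fewer.
\end{proof}

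\begin{lemma}\label{lem:sum}
For every matroid $M$:
\begin{enumerate}[\rm(a)]
\item $\sum_{A\ni f}w_M(A)=t\,h(M)$ for each $f\in E$;
\item $\sum_{A\ne\emptyset}w_M(A)=t(1-t)\frac{d}{dt}h(M)+rt\,h(M)$.
\end{enumerate}
The coefficient of $t^{i+1}$ in {\rm(b)} is $(i+1)h_{i+1}+(r-i)h_i$.
\end{lemma}

\begin{proof}
We use induction on $|E|$. If $M$ has a loop, everything vanishes. If $M$ is free, then $w_M(A)=t$ for singletons and $w_M(A)=0$ otherwise, so both identities hold.

Otherwise $M$ has a circuit with at least two elements, so we can choose $e\ne f$ that is not a coloop. Summing Lemma \ref{lem:dc} over the sets $A\ni f$ gives (a). Summing over all $A$, and adding the term $w_M(\{e\})$, shows that the left side $L(M)$ of (b) satisfies
\[
L(M)=L(M\del e)+t\,L(M/e)+t\,h(M/e).
\]
By \eqref{eq:dc}, the right side satisfies the same recursion.
\end{proof}

\begin{lemma}\label{lem:K}
If $e$ is not a loop of $M$, then
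\[
K(M,e):=t\,h(M\del e)-\sum_{\substack{A\subseteq E-e\\ A\text{ spans }e}}w_{M\del e}(A)\ \ge\ 0 .
\]
\end{lemma}

\begin{proof}
We use induction on $|E|$. Put $N=M\del e$. If $N$ has a loop then $K=0$. If some $f$ is parallel to $e$, then a flat of $N$ spans $e$ exactly when it contains $f$, so $K=0$ by Lemma \ref{lem:sum}(a). Assume neither case occurs. If $N$ is free then $K=t$.

Otherwise choose $f$ that is not a coloop of $N$. The set $\{f\}$ does not span $e$. Let $A\subseteq E-e-f$ be nonempty. If $w_N(A+f)\ne0$, then $A+f$ is connected, so $A$ spans $f$. In that case $A+f$ spans $e$ if and only if $A$ does. By Lemma \ref{lem:dc}, the sum in the definition of $K$ therefore equals
\[
\sum_{\substack{A\subseteq E-e-f\\ A\text{ spans }e\text{ in }M}}\big(w_{N\del f}(A)+t\,w_{N/f}(A)\big).
\]
A set that spans $e$ in $M$ also spans it in $M/f$, and $e$ is not a loop of $M/f$. Hence $K(M,e)\ge K(M\del f,e)+t\,K(M/f,e)\ge0$.
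\end{proof}

\section{A bilinear form}

Let $M$ be loopless. Let $V_E$ be the real vector space with basis $\gamma$, $\delta$ and $x_A$ for $\emptyset\ne A\subseteq E$. Let $\pi(y)$ denote the coefficient of $\delta$ in $y\in V_E$. Define a symmetric bilinear map $\ip{\cdot}{\cdot}_M\colon V_E\times V_E\to\mathbb R[t]$ by
\begin{gather*}
\ip\delta\delta=h(M),\qquad \ip\gamma\delta=t\,h(M),\qquad \ip\gamma\gamma=t^2h(M),\\
\ip{x_A}\delta=w_M(A),\qquad \ip{x_A}\gamma=t\,w_M(A),\\
\ip{x_A}{x_B}=w_M(A,B)\ \text{ if }A\subsetneq B,\qquad \ip{x_A}{x_B}=0\ \text{ if $A,B$ are incomparable},
\end{gather*}
and, for any choice of $f\in A$,
\begin{equation}\label{eq:diag}
\ip{x_A}{x_A}=t\,w_M(A)-\sum_{B\supsetneq A}w_M(A,B)-\sum_{f\in G\subsetneq A}w_M(G,A).
\end{equation}
This does not depend on $f$. Indeed, the coefficient of $t^{r(A)-1}$ in Lemma \ref{lem:sum}(a) for $M|A$ gives
\[
\sum_{f\in G\subsetneq A}\beta(M|G)\,\beta\big((M|A)/G\big)=h_{r(A)-2}(M|A).
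\]

Let $Z_M\subseteq\ker\pi$ be the span of the vectors $x_A$ with $A$ not a flat, and of the vectors
\[
\ell_f=\gamma-\sum_{A\ni f}x_A\qquad(f\in E).
\]

\begin{lemma}\label{lem:rad}
The subspace $Z_M$ is orthogonal to $V_E$.
\end{lemma}

\begin{proof}
If $A$ is not a flat, all weights involving $A$ vanish. The vector $\ell_f$ is orthogonal to $\gamma$ and $\delta$ by Lemma \ref{lem:sum}(a). It is orthogonal to $x_A$ by \eqref{eq:diag} when $f\in A$. When $f\notin A$, use \eqref{eq:fact} and Lemma \ref{lem:sum}(a) for $M/A$.
\end{proof}

On the span of $\gamma$, $\delta$ and the $x_F$ with $F$ a flat, the form depends only on the lattice of flats. So simplifying $M$ only removes basis vectors that lie in $Z_M$.

Now let $M$ be simple, and let $e$ be an element that is not a coloop. Both $M\del e$ and $M/e$ are loopless. Divide the nonempty subsets of $E-e$ into the family $\mathcal S$ of those that span $e$ and the family $\mathcal T$ of those that do not. Define a linear map $\theta\colon V_{E-e}\to V_E$ by
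\[
\theta\gamma=\gamma,\qquad\theta\delta=\delta,\qquad\theta x_A=x_A+x_{A+e},
\]
and put
\[
\phi=\gamma-\sum_{A\in\mathcal S}x_A\in V_{E-e},\qquad
p_e=x_{\{e\}}+\sum_{A\in\mathcal T}x_{A+e}\in V_E .
\]
Let $U\subseteq\ker\pi$ be the span of the vectors $x_{A+e}$ with $A\in\mathcal T$.

\begin{lemma}\label{lem:split}
For all $y,z\in V_{E-e}$ the following hold.
\begin{enumerate}[\rm(a)]
\item $\ip{\theta y}{\theta z}_M=\ip yz_{M\del e}+t\ip yz_{M/e}$.
\item $V_E=\theta V_{E-e}+U+Z_M$. The vectors $x_{A+e}$ with $A\in\mathcal T$ are orthogonal to each other and to $\theta V_{E-e}$, and they satisfy $\ip{x_{A+e}}{x_{A+e}}_M\le0$.
\item $p_e\equiv\theta\phi$ modulo $Z_M$, and $\ip{p_e}{\theta y}_M=t\ip\delta y_{M/e}$. Consequently
\begin{equation}\label{eq:glue}
\ip\phi y_{M\del e}=t\,\ip{\delta-\phi}y_{M/e}.
\end{equation}
\item $\ip{\gamma-p_e}{\delta-p_e}_M\ge0$. If $f\ne e$ is not a coloop, then $\ip{p_e}{p_f}_M\ge0$.
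\end{enumerate}
\end{lemma}

\begin{proof}
(a) For pairs of basis vectors other than $(x_A,x_A)$, this is \eqref{eq:dc} and Lemma \ref{lem:dc}. For $f\ne e$ we have $\theta\ell_f=\ell_f$, so both sides vanish on $(\ell_f,x_A)$. Taking $f\in A$ gives the remaining case.

(b) If $A\in\mathcal S$, then $A$ is not a flat of $M$. So $x_A\equiv0$ and $x_{A+e}\equiv\theta x_A$ modulo $Z_M$. If $A\in\mathcal T$, then $x_{A+e}\equiv0$ and $x_A\equiv\theta x_A$ modulo $U$. The vector $x_{\{e\}}$ is eliminated by $\ell_e$. This proves the first assertion.

Let $A\in\mathcal T$. Then $e$ is a coloop of $M|(A+e)$, so $\beta(M|(A+e))=0$. Hence $x_{A+e}$ is orthogonal to $\gamma$, to $\delta$, and to $x_B$ for $B\supsetneq A+e$. For $G\subsetneq A+e$, the element $e$ is a coloop of either $M|G$ or $(M|(A+e))/G$. So $w_M(G,A+e)=0$ unless $G=\{e\}$ or $G=A$. In both of these cases the weight equals
\[
q_A=\beta(M|A)\,t^{r(A)+1}\,h\big(M/(A+e)\big)\ge0 .
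\]
By \eqref{eq:diag} with $f=e$, we have $\ip{x_{A+e}}{x_{A+e}}=-q_A$. Thus $\ip{x_{A+e}}{\theta x_A}=q_A-q_A=0$, and the other assertions follow.

(c) Modulo $Z_M$ we have $\theta\phi\equiv\gamma-\sum_{A\in\mathcal S}x_{A+e}=p_e+\ell_e$. By (b), $\ip{p_e}{\theta y}=\ip{x_{\{e\}}}{\theta y}$. This equals $t\ip\delta y_{M/e}$, because $w_M(\{e\})=t\,h(M/e)$ and $w_M(\{e\},A+e)=t\,w_{M/e}(A)$. Comparing with (a) for the pair $(\phi,y)$ gives \eqref{eq:glue}.

(d) By (a) and (c), $\ip{\theta y}{\delta-p_e}_M=\ip y\delta_{M\del e}$. Taking $y=\gamma-\phi$ gives
\[
\ip{\gamma-p_e}{\delta-p_e}_M=\sum_{A\in\mathcal S}w_{M\del e}(A)\ge0 .
\]
By (b) and (c), $p_e$ is orthogonal to $U+Z_M$. Modulo this subspace, each $x_B$ with $B\ne\{e\}$ is either $0$ or some $\theta x_A$, and $\ip{p_e}{\theta x_A}=t\,w_{M/e}(A)\ge0$. The vector $p_f$ is a sum of such $x_B$.
\end{proof}

Putting $y=\delta$ in \eqref{eq:glue} gives a second expression for the polynomial of Lemma \ref{lem:K}:
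\begin{equation}\label{eq:K}
K(M,e)=\ip\phi\delta_{M\del e}=t(1-t)\,h(M/e)+X_e,\qquad X_e:=t\sum_{A\in\mathcal S}w_{M/e}(A)\ge0 .
\end{equation}

\section{The signature theorem and Theorem \ref{thm:A}}

Call a real symmetric bilinear form \emph{hyperbolic} if it has at most one positive eigenvalue. This property is preserved by limits, by pullback along linear maps, and by subtracting a positive semidefinite form. If $Q$ is hyperbolic and $Q(y,y)>0$, then $Q$ is negative semidefinite on $y^\perp$. We write $\pi^2$ for the form $(y,z)\mapsto\pi(y)\pi(z)$, and $[t^k]$ for the coefficient of $t^k$.

\begin{theorem}\label{thm:sig}
For every loopless matroid $M$ and every $k\ge2$, the form
\[
[t^k]\ip\cdot\cdot_M+\frac{g_k(M)^+}{k-1}\,\pi^2
\]
on $V_E$ is hyperbolic.
\end{theorem}

The inductive step is the following fact of linear algebra.

\begin{lemma}\label{lem:glue}
Let $Q_1,Q_2$ be symmetric forms on a finite-dimensional real space $V$. Let $\pi$ be a linear functional, and let $\delta,\phi\in V$ satisfy $\pi(\delta)=1$, $\pi(\phi)=0$ and
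\[
Q_2(\phi,\cdot)=Q_1(\delta-\phi,\cdot),\qquad \kappa:=Q_2(\phi,\delta)>0 .
\]
If $Q_1+a_1\pi^2$ and $Q_2+a_2\pi^2$ are hyperbolic and $a_1\ge0$, then
\[
Q_1+Q_2+\Big(a_2+\frac{a_1\kappa}{a_1+\kappa}\Big)\pi^2
\]
is hyperbolic.
\end{lemma}

\begin{proof}
The form $S=(Q_1+a_1\pi^2)\oplus(Q_2+a_2\pi^2)$ on $V\oplus V$ has at most two positive eigenvalues. The vector $C=(\delta-\phi,-\phi)$ satisfies
\[
S(C,C)=Q_2(\phi,\delta-\phi)+a_1+Q_2(\phi,\phi)=a_1+\kappa>0 .
\]
So $S$ is hyperbolic on $C^\perp$. For $y\in V$ we have $S(C,(y,y))=a_1\pi(y)$. The orthogonal projection of $(y,y)$ to $C^\perp$ therefore has square
\[
Q_1(y,y)+Q_2(y,y)+\Big(a_1+a_2-\frac{a_1^2}{a_1+\kappa}\Big)\pi(y)^2 .
\]
Thus the form in the statement is a pullback of $S|_{C^\perp}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sig}]
To make $\kappa$ strictly positive we perturb the coefficient functionals. Fix $0<\varepsilon<1$, and for a polynomial $F$ put
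\[
\lambda_k(F)=[t^k]\frac{F}{1-\varepsilon t}.
\]
Then $\lambda_k(tF)=\lambda_{k-1}(F)$, and $\lambda_k(F)\ge0$ if $F\ge0$. Put $G_k(M)=\lambda_k((1-t)h(M))$. We prove, by induction on $|E|$ and for all $k\ge2$ at once, that
\begin{equation}\label{eq:eps}
\lambda_k\ip\cdot\cdot_M+\frac{G_k(M)^+}{k-1}\,\pi^2
\end{equation}
is hyperbolic. The theorem follows as $\varepsilon\to0$. We may assume that $M$ is simple.

Suppose that $M$ is free, possibly empty. Then $G_k(M)=\varepsilon^k-\varepsilon^{k-1}<0$. Modulo $Z_M$, the space $V_E$ is spanned by $\gamma$, $\delta$ and the $x_B$ with $|B|\ge2$. These $x_B$ are orthogonal to each other and to $\gamma,\delta$. Moreover $\ip{x_B}{x_B}$ is $-t^2$ if $|B|=2$, and $0$ otherwise. On $\gamma,\delta$ the Gram matrix of \eqref{eq:eps} is
$\varepsilon^{k-2}\left(\begin{smallmatrix}1&\varepsilon\\ \varepsilon&\varepsilon^2\end{smallmatrix}\right)$,
which has rank one. So \eqref{eq:eps} is hyperbolic.

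Otherwise choose $e$ that is not a coloop. On $V_{E-e}$ put
\[
Q_1=\lambda_{k-1}\ip\cdot\cdot_{M/e},\qquad Q_2=\lambda_k\ip\cdot\cdot_{M\del e}.
\]
Put $a=G_k(M\del e)$ and $b=G_{k-1}(M/e)$, so that $G_k(M)=a+b$. By \eqref{eq:glue}, $Q_2(\phi,\cdot)=Q_1(\delta-\phi,\cdot)$. By \eqref{eq:K},
\[
\kappa=Q_2(\phi,\delta)=\lambda_k(K(M,e))\ge b .
\]
The polynomial $K(M,e)$ is nonnegative by Lemma \ref{lem:K}, and its coefficient of $t$ is at least $1$ by \eqref{eq:K}. So $\kappa\ge\varepsilon^{k-1}>0$.

We apply Lemma \ref{lem:glue}. By induction we may take $a_2=a^+/(k-1)$. If $k\ge3$, we may take $a_1=b^+/(k-2)$. Since $\kappa\ge b^+$,
\begin{equation}\label{eq:harm}
\frac{a_1\kappa}{a_1+\kappa}\ge\frac{b^+}{k-1}.
\end{equation}
If $k=2$, then $Q_1$ vanishes on the hyperplane $\ker\pi$, because all pairings among $\gamma$ and the $x_A$ are divisible by $t^2$. So $Q_1+a_1\pi^2$ is hyperbolic for every $a_1$. We let $a_1\to\infty$, and the left side of \eqref{eq:harm} tends to $\kappa\ge b^+$.

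In both cases $Q_1+Q_2+\frac{a^++b^+}{k-1}\pi^2$ is hyperbolic. Since $a^++b^+\ge(a+b)^+$, Lemma \ref{lem:split}(a) shows that \eqref{eq:eps} is hyperbolic on $\theta V_{E-e}$. By Lemmas \ref{lem:rad} and \ref{lem:split}(b), the subspace $U+Z_M$ is negative semidefinite and orthogonal to $\theta V_{E-e}$, and the two subspaces span $V_E$. So \eqref{eq:eps} is hyperbolic on $V_E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We may assume that $\Delta=\BC(M)$, with $M$ simple of rank $r$ on $n$ elements. Put $c=n-r=h_1$. Let $Q$ be the form of Theorem \ref{thm:sig} with $k=i+1$. Its Gram matrix on $\gamma,\delta$ is
\[
\begin{pmatrix}h_{i-1}&h_i\\ h_i&h_{i+1}+g_{i+1}^+/i\end{pmatrix}.
\]
Since $h_{i-1}>0$, the determinant is at most zero. This is \eqref{eq:A}.

Every set of at most $i+1$ vertices is a face if and only if
\begin{equation}\label{eq:unif}
h_j=\binom{c+j-1}{j}\qquad(0\le j\le i+1).
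\end{equation}
Equality in \eqref{eq:A} is immediate in this case, and also when $h_{i-1}=h_i=h_{i+1}$.

Conversely, suppose that equality holds, and put $\rho=h_i/h_{i-1}$. The vector $\delta-\rho\gamma$ is isotropic and lies in the negative semidefinite space $\gamma^\perp$. Hence it is $Q$-orthogonal to all of $V_E$. Pairing it with $\sum_Ax_A$ and using Lemma \ref{lem:sum}(b) gives
\[
(i+1)h_{i+1}+(r-i)h_i=\rho\big(ih_i+(r-i+1)h_{i-1}\big).
\]
That is, $g_{i+1}=i(\rho h_i-h_{i+1})$, and the right side equals $g_{i+1}^+$ by assumption. So $g_{i+1}\ge0$. If $g_{i+1}=0$, then $h_{i-1}=h_i=h_{i+1}$. Assume from now on that $g_{i+1}>0$, so that $\rho>1$.

We claim that $[t^{i+1}]X_e=0$ whenever $e$ is not a coloop. If $h_{i-1}(M/e)=0$, this holds because $w_{M/e}(A)\le t\,h(M/e)$ by Lemma \ref{lem:sum}(a). Otherwise, pairing $\delta-\rho\gamma$ with $x_{\{e\}}$ gives $h_i(M/e)=\rho\,h_{i-1}(M/e)$, so $b=g_i(M/e)>0$. Repeat the application of Lemma \ref{lem:glue} above with $\varepsilon=0$. This is allowed by Theorem \ref{thm:sig}, since $\kappa=b+[t^{i+1}]X_e>0$. If $\kappa>b$, then \eqref{eq:harm}, or its limit when $k=2$, is strict. That makes \eqref{eq:A} strict, so the claim holds.

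Next suppose that $[t^{i+1}]w_M(A)>0$ for some $A$ with $|A|\ge2$. Then $M|A$ is simple and connected. It has an element $e$ with $\beta((M|A)/e)>0$: by \eqref{eq:dc}, any element of a minimal connected spanning restriction of $M|A$ will do. The set $A-e$ spans $e$, and $t\,w_{M/e}(A-e)$ is a positive constant multiple of $w_M(A)$. This contradicts the claim.

So only singletons contribute to the coefficient of $t^{i+1}$ in Lemma \ref{lem:sum}. Summing (a) over all $f$ and comparing with (b) gives $nh_i=(i+1)h_{i+1}+(r-i)h_i$. This says that $\eta_{i+1}=c-1=\eta_1$. By \eqref{eq:eta}, $\eta_j=c-1$ for $1\le j\le i+1$, which is \eqref{eq:unif}.
\end{proof}

\section{Two lemmas on Macaulay's function}\label{sec:mac}

For $i\ge1$, every positive integer has a unique expansion
\[
v=\binom{a_i}{i}+\dots+\binom{a_j}{j},\qquad a_i>\dots>a_j\ge j\ge1 .
\]
One puts $v\mac i=\binom{a_i+1}{i+1}+\dots+\binom{a_j+1}{j+1}$ and $0\mac i=0$. Note that $v\mac i\ge v$.

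The \emph{shadow} $\partial X$ of a set $X$ of monomials of degree $i+1$ is the set of their divisors of degree $i$. Order the monomials of each degree in $z_0,z_1,\dots$ as follows: of two monomials, the earlier one has the smaller exponent at the last variable where they differ. We use Macaulay's theorem in the following form; see \cite[Section 4.2]{BrH} and \cite[Section II.2]{St96}.
\begin{itemize}
\item Every finite set $X$ satisfies $|X|\le|\partial X|\mac i$.
\item If $X$ is an initial segment, then so is $\partial X$, and $|X|\le a\mac i$ implies $|\partial X|\le a$.
\end{itemize}
The first lemma is a standard kind of consequence; compare the lemma on shifted sums in \cite[Section 3]{HSZ}.

\begin{lemma}\label{lem:add}
Let $i\ge2$, and let $a,a',b,b'$ be nonnegative integers with $a'\le a\mac i$, $b'\le b\mac{i-1}$ and $b'\le a+b$. Then $a'+b'\le(a+b)\mac i$.
\end{lemma}

\begin{proof}
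Let $X$ consist of the first $a'$ monomials of degree $i+1$ in $z_1,z_2,\dots$. Let $Y$ consist of the first $b'$ monomials of degree $i$ in $z_0,z_1,\dots$. Then $|\partial X|\le a$ and $|\partial Y|\le b$. Replacing a variable by $z_0$ never moves a monomial later. So $Y=z_0\,\partial Y\sqcup Y_0$, where $Y_0$ is an initial segment in $z_1,z_2,\dots$.

The shadow of $X\sqcup z_0Y$ is $z_0\,\partial Y\sqcup(\partial X\cup Y_0)$. One of the initial segments $\partial X$ and $Y_0$ contains the other. Hence this shadow has either $|\partial Y|+|\partial X|$ or $|Y|$ elements, and both numbers are at most $a+b$.
\end{proof}

We also need lower bounds for $v\mac i$. Binomial coefficients with a real upper argument are the usual polynomials.

\begin{lemma}\label{lem:low}
Let $i$ and $v$ be positive integers.
\begin{enumerate}[\rm(a)]
\item $(i+1)(v\mac i+1)\ge(i+2)v$.
\item If $z\ge i$ is real and $v\ge\binom zi$, then $(i+1)v\mac i\ge zv$.
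\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Phi_i$ be the function on $[0,\infty)$ that interpolates linearly between the values $\Phi_i\big(\binom ai\big)=a\binom ai$, for integers $a\ge i-1$. Its slope between $\binom ai$ and $\binom{a+1}i$ is
\[
\sigma_a=a+\frac{a+1}{i},
\]
so it is convex. We first show, by induction on $i$, that
\begin{equation}\label{eq:Phi}
(i+1)v\mac i\ge\Phi_i(v)\qquad\text{for all integers }v\ge0 .
\end{equation}
For $i=1$ this reads $v(v+1)\ge v^2$, and for $v=0$ it is trivial. Let $i\ge2$, and write $v=\binom ai+q$ with $a\ge i$ and $0\le q<\binom a{i-1}$. Then $v\mac i=\binom{a+1}{i+1}+q\mac{i-1}$, so \eqref{eq:Phi} is equivalent to
\begin{equation}\label{eq:q}
\binom ai+(i+1)\,q\mac{i-1}\ge\sigma_a\,q .
\end{equation}

\emph{Case $i=2$.} Here \eqref{eq:q} reads $a(a-1)\ge q(3a-2-3q)$. The right side is at most $(3a-2)^2/12$, which is at most $a(a-1)$ for $a\ge2$.

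\emph{Case $a=i$.} Here $q\le i-1$ and $q\mac{i-1}=q$, so \eqref{eq:q} reads $1\ge q/i$.

\emph{Case $a=i+1$.} The expansion of $q$ in degree $i-1$ has some number $l\ge0$ of terms $\binom{j+1}j\le i$, followed by at most $i-1-l$ terms equal to $1$. So $q\mac{i-1}=q+l$ and $q\le(l+1)(i-1)$. Now \eqref{eq:q} reads $(i+1)(l+1)\ge(1+2/i)q$, which follows.

\emph{Case $i\ge3$ and $a\ge i+2$.} By induction it suffices to prove that
\[
\binom ai+\frac{i+1}{i}\,\Phi_{i-1}(q)\ge\sigma_aq\qquad\text{for real }0\le q\le\binom a{i-1}.
\]
This is clear at $q=0$, so it is enough to check the breakpoints $q=\binom p{i-1}$ with $i-1\le p\le a$. Put $m=a-p$ and $b=p-i+1$. Then $m,b\ge0$ and $m+b\ge3$. The required inequality is $\binom ai\ge q\big(m+\frac{m+1}i\big)$. Vandermonde's identity gives
\[
\binom ai\ge\binom pi+m\binom p{i-1}+\binom m2\binom p{i-2}=q\left(\frac bi+m+\binom m2\frac{i-1}{b+1}\right).
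\]
So it suffices to show that $(b+1)+\binom m2\frac{i(i-1)}{b+1}\ge m+2$. If $m\le1$, this holds because $b\ge2$. If $m\ge2$, the left side is at least $2\sqrt{3m(m-1)}\ge m+2$. This proves \eqref{eq:Phi}.

(a) We have $\sigma_i\le i+2\le\sigma_{i+1}$ and $\Phi_i(i+1)=(i+1)^2$. By convexity, $\Phi_i(v)\ge(i+2)v-(i+1)$. Now use \eqref{eq:Phi}.

(b) Increasing $z$, we may assume that $v=\binom zi$. With $a=\lfloor z\rfloor$,
\[
\Phi_i(v)-zv=(\sigma_a-z)\binom zi-(\sigma_a-a)\binom ai .
\]
On $[a,a+1]$ the function $z\mapsto(\sigma_a-z)\binom zi$ is a product of positive linear functions, so it is log-concave. It takes the same value at the two endpoints. Hence $\Phi_i(v)\ge zv$, and \eqref{eq:Phi} finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:B}}

We may assume that $\Delta=\BC(M)$. If $g_{i+1}>0$, then $g_i>0$ by \eqref{eq:eta}. For $i=1$, the inequality $\eta_2\le\eta_1$ says that $g_2\le\binom{g_1+1}2=g_1\mac1$.

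Suppose that the theorem fails. Among all counterexamples $(M,i)$, choose one for which the number $n$ of elements is smallest. Then $M$ is simple and has no coloops, and $i\ge2$. Put
\[
u=g_{i+1},\qquad v=g_i,\qquad\text{so that }\ u\ge v\mac i+1>v>0 .
\]
Let $r$ be the rank of $M$. Since $h_{i+1}>0$, we have $r\ge i+2$. We will show that $n$ is small compared with $r$, and that $g_i(M/e)\le0$ for every $e$. These two facts will contradict Theorem \ref{thm:sig}.

\medskip\noindent\emph{Step 1: $M$ has few elements.}
Define a real number $\xi$ by $(i+1)u=(\xi+i)v$. Lemma \ref{lem:low} gives
\begin{equation}\label{eq:xi}
\xi\ge2,\qquad v<\binom{\xi+i}{i}.
\end{equation}
By the definition of $\eta_j$, we have $h_j=h_{j-1}(\eta_j+j)/j$. It follows that $\xi+i=\eta_{i+1}(1+i/\eta_i)$. Since $0<\eta_{i+1}\le\eta_i$, this gives
\begin{equation}\label{eq:order}
\xi\le\eta_{i+1}\le\eta_i .
\end{equation}
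Using \eqref{eq:eta} again,
\begin{equation}\label{eq:v}
v=\frac{\eta_i}{i}\,h_{i-1}\ \ge\ \frac{h_1\,\eta_i}{i!}\prod_{j=2}^{i-1}(\eta_i+j).
\end{equation}
We draw two conclusions. First, $h_1=\eta_1+1\ge\eta_i+1$, so $v\ge\binom{\eta_i+i-1}{i}$. By \eqref{eq:xi},
\begin{equation}\label{eq:etabound}
\eta_i<\xi+1\le\tfrac32\,\xi .
\end{equation}
Second, replace $\eta_i$ by $\xi$ on the right of \eqref{eq:v} and compare with \eqref{eq:xi}. This gives
\[
h_1<\frac{(\xi+1)(\xi+i)}{\xi}\le\xi+1+\tfrac32\,i .
\]
As $h_1=n-r$ and $i\le r-2$, we obtain
\begin{equation}\label{eq:few}
n<\tfrac52\,r+\xi-2 .
\end{equation}

For the rest of the proof, write $y\cdot z$ for the hyperbolic form of Theorem \ref{thm:sig} with $k=i+1$, and write $y^2=y\cdot y$. Put $D=\delta-\gamma$. Then
\[
\gamma^2=h_{i-1}>0,\qquad D\cdot\gamma=v>0,\qquad D^2=u+\frac ui-v=\frac{\xi v}{i}>0 .
\]
By Lemma \ref{lem:split}(c), for every $e\in E$,
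\[
p_e\cdot\gamma=h_{i-1}(M/e),\qquad p_e\cdot\delta=h_i(M/e),\qquad p_e\cdot D=g_i(M/e).
\]
Since $\pi(\gamma)=\pi(p_e)=0$, Lemma \ref{lem:split}(d) gives
\begin{equation}\label{eq:pos}
(\gamma-p_e)\cdot(\delta-p_e)\ge0,\qquad p_e\cdot p_f\ge0\quad(e\ne f).
\end{equation}

\medskip\noindent\emph{Step 2: $g_i(M/e)\le v$ for every $e$.}
Put $R=\gamma-p_e$. Lemma \ref{lem:sum}(a) gives $t\,h(M/e)=w_M(\{e\})\le t\,h(M)$, so $R\cdot\gamma\ge0$. By \eqref{eq:pos}, $R\cdot(R+D)\ge0$. Suppose that $R\cdot D<0$. Then $R^2>0$. The vector $vR-(R\cdot\gamma)D$ is orthogonal to $\gamma$, and its square is
\[
v^2R^2-2v(R\cdot\gamma)(R\cdot D)+(R\cdot\gamma)^2D^2>0 .
\]
This contradicts hyperbolicity. Hence $v-g_i(M/e)=R\cdot D\ge0$.

\medskip\noindent\emph{Step 3: $g_i(M/e)\le0$ for every $e$.}
Put
\[
a=g_i(M\del e),\quad a'=g_{i+1}(M\del e),\quad b=g_{i-1}(M/e),\quad b'=g_i(M/e).
\]
By \eqref{eq:dc}, $a+b=v$ and $a'+b'=u$. By Step 2, $b'\le v$, so $a'\ge u-v>0$. Suppose that $b'>0$. By the minimality of $M$, we have $a,b>0$, $a'\le a\mac i$ and $b'\le b\mac{i-1}$. Lemma \ref{lem:add} then gives $u\le v\mac i$, a contradiction.

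\medskip\noindent\emph{Step 4: the contradiction.}
Put $p=\sum_ep_e$ and $\nu=(p\cdot\delta)/h_i\ge0$. We bound $\nu$ in two ways.

Let $m_A=[t^{i+1}]w_M(A)\ge0$. The singletons contribute $\sum_em_{\{e\}}=\nu h_i$. Since $M$ is simple, $m_A=0$ when $|A|=2$. Lemma \ref{lem:sum} gives
\[
\sum_A|A|\,m_A=nh_i,\qquad\sum_Am_A=(r+1+\eta_{i+1})\,h_i .
\]
With \eqref{eq:order}, this yields $n\ge3(r+1+\xi)-2\nu$. Comparing with \eqref{eq:few} gives $2\nu>\frac r2+2\xi+5$. Substituting this back into \eqref{eq:few} and using $\xi\ge2$, we get
\begin{equation}\label{eq:nu1}
n<10\nu-9\xi-27\le10\nu-45 .
\end{equation}

On the other hand, \eqref{eq:pos} gives $p_e^2\ge p_e\cdot\gamma+p_e\cdot\delta-h_i\ge-h_i$, and hence $p^2\ge-nh_i$. By Step 3, $p\cdot D\le0$. So $\alpha:=p\cdot\gamma$ satisfies $\alpha\ge\nu h_i$. The vector $p-(\alpha/v)D$ is orthogonal to $\gamma$, so
\[
0\ \ge\ \Big(p-\frac\alpha vD\Big)^2\ \ge\ -nh_i+\frac{\alpha^2\xi}{iv}.
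\]
By \eqref{eq:etabound}, $iv=\eta_ih_{i-1}\le\frac32\xi h_i$. Therefore $n\ge\frac23\nu^2$. Together with \eqref{eq:nu1}, this gives
\[
0>\tfrac23\nu^2-10\nu+45=\tfrac23\big(\nu-\tfrac{15}2\big)^2+\tfrac{15}2,
\]
which is impossible. \qed

\section{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:f}]
Let $h(t)=\sum_jh_jt^j$. Then $f_j=[t^j]\,h(t)/(1-t)^{d-j+1}$ for $0\le j\le d$. Write $h(t)/(1-t)^{d-k+2}=\sum_ja_jt^j$. Then
\[
f_{k-1}=a_{k-1},\qquad f_k=a_k-a_{k-1},\qquad f_{k+1}=a_{k+1}-2a_k+a_{k-1}.
\]
A circuit with $m+2$ elements has $h$-polynomial $1+t+\dots+t^m$. Taking a direct sum with $d-k+2$ long circuits, we see that $a_0,\dots,a_{k+1}$ is the beginning of a broken circuit $h$-vector. By Theorem \ref{thm:A},
\[
f_k^2-f_{k-1}f_{k+1}=a_k^2-a_{k-1}a_{k+1}\ge\frac{a_{k-1}(a_{k+1}-a_k)}k=\frac{f_{k-1}(f_k+f_{k+1})}k .
\]
This rearranges to the stated inequality.

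Counting pairs of nested faces shows that $q=kf_k/f_{k-1}$ is at most $n-k+1$. Hence $q-1\le q\,\frac{n-k}{n-k+1}$, which gives the log-concavity of $f_k/\binom nk$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:St}]
Here $h$ is the $h$-vector of $\IN(M)$. If $h_{s-1}\le h_s$, then $h_0\le\dots\le h_s$ by log-concavity. By Theorem \ref{thm:B}, some order ideal $\mathcal O$ of monomials has degree sequence $(g_0,\dots,g_s)$. We use a well-known construction. For a new variable $z$, the set
\[
\{\mu z^j:\ \mu\in\mathcal O,\ j\ge0,\ \deg\mu+j\le s\}
\]
is an order ideal with degree sequence $(h_0,\dots,h_s)$. All its maximal elements have degree $s$.

Now suppose that $M$ has rank $r\ge1$ and has $r+1$ disjoint bases. Then $M$ has no coloops, so $s=r$. Counting pairs of a face and one of its vertices gives the standard identity
\[
\sum_eh_{r-1}(\IN(M/e))=rh_r+h_{r-1}.
\]
For any ordering of $E$, the number $h_{r-j}$ counts the bases with exactly $j$ internally active elements \cite{Bj}. Fix a basis $B$ and order its elements first. Every cocircuit meets $B$, so every internally active element of any basis lies in $B$. If $e$ is the only internally active element of a basis $B'$, then $B'-e$ is a basis of $M/e$ with no internally active element. Hence $\sum_{e\in B}h_{r-1}(\IN(M/e))\ge h_{r-1}$. Summing over $r+1$ disjoint bases gives $rh_r+h_{r-1}\ge(r+1)h_{r-1}$, that is, $h_r\ge h_{r-1}$.
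\end{proof}

\end{document}
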